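# Elliptic and Parabolic Isometries of the Fine Curve Graph in Higher Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The homeomorphism group of a closed oriented surface $S$ of genus at least two acts on the fine curve graph, which Bowden, Hensel and Webb have shown to be Gromov hyperbolic. We prove that a group of homeomorphisms has bounded orbits in this graph if and only if a subgroup of finite index has bounded deviation along a simple closed geodesic. With the description of hyperbolic elements by Guihéneuf and Militon, this completes the classification of homeomorphisms isotopic to the identity as elliptic, parabolic or hyperbolic.

## 1. Introduction

Much of the structure of the mapping class group can be read from its action on the curve complex. Masur and Minsky ([MM]) showed that this complex is Gromov hyperbolic and that pseudo-Anosov classes act with positive translation length. By a theorem of Ivanov ([Iv]), it follows that a subgroup has bounded orbits exactly when a subgroup of finite index fixes the isotopy class of a curve.

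To study homeomorphisms rather than their isotopy classes, Bowden, Hensel and Webb ([BHW1]) introduced the *fine curve graph* $\mathcal C^\dagger(S)$. Its vertices are the essential simple closed curves themselves, and disjoint curves are joined by an edge. This graph is again connected and Gromov hyperbolic. A homeomorphism is called *elliptic* if its orbits in the graph are bounded, *hyperbolic* if its translation length is positive, and *parabolic* otherwise. Bowden, Hensel, Mann, Militon and Webb ([BHMMW]) showed that all three types occur, and began the task of recognizing the type from the dynamics on the surface.

For a torus homeomorphism isotopic to the identity, this task is finished. It is hyperbolic exactly when its rotation set has interior ([BHMMW]), and Guihéneuf and Militon ([GM1]) proved that it is elliptic exactly when it has bounded deviation in a rational direction. In higher genus they have characterized the hyperbolic elements ([GM2]). To our knowledge the problem of telling elliptic from parabolic elements in higher genus has remained open; see the introduction of [BHW2]. We solve it here.

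Throughout, $S$ is a closed oriented hyperbolic surface. A homeomorphism $f$ isotopic to the identity has a unique lift $\tilde f$ to $\mathbf H^2$ that commutes with the deck group. We say that $f$ has *bounded deviation* along a simple closed geodesic $\gamma$ if the number of lifts of $\gamma$ separating $x$ from $\tilde f^n(x)$ is bounded, uniformly in $x\in\mathbf H^2$ and $n\in\mathbf Z$.

**Theorem 1.1.** *A homeomorphism of $S$ isotopic to the identity is elliptic if and only if it has bounded deviation along some simple closed geodesic.*

Our starting point is Klarreich's description of the boundary of the curve complex ([Kl]). She passes to a compact space of foliations, and shows that a sequence at bounded distance from a base point cannot converge to a minimal foliation. The reason is that a chain of disjoint curves survives in the limit, and minimality propagates along the chain. We carry this out for actual curves, in a compact space of *fine laminations* that records the limits of their subarcs. The role of the minimal foliations is played by the *filling* laminations, defined in Section 3.

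The method applies to any group of homeomorphisms, once deviation is defined for all maps that preserve the isotopy class of $\gamma$ (see Section 2).

**Theorem 1.2.** *Let $G$ be any subgroup of $\mathrm{Homeo}(S)$ and let $\alpha$ be an essential simple closed curve. The following are equivalent.*

1. *$G$ has bounded orbits in $\mathcal C^\dagger(S)$.*
2. *No sequence of curves in $G\alpha$ converges to a filling lamination.*
3. *There is a simple closed geodesic $\gamma$ such that a subgroup of finite index in $G$ preserves the isotopy class of $\gamma$ and has bounded deviation along $\gamma$.*

The limiting argument alone does not give (3). It attaches a geodesic and a bound to each limit of $G\alpha$, but both depend on the limit. We make them uniform by choosing a generic point in a minimal set for the action of $G$ on laminations.

The theorem of [GM2] states that a homeomorphism of $S$ isotopic to the identity is hyperbolic if and only if it is isotopic to a pseudo-Anosov map relative to a finite invariant set. With Theorem 1.1 it gives the full classification.

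**Theorem 1.3.** *Let $f$ be a homeomorphism of $S$ isotopic to the identity. Then $f$ is hyperbolic if it is pseudo-Anosov relative to a finite invariant set, elliptic if it has bounded deviation along a simple closed geodesic, and parabolic in every other case.*

The translations of the torus act minimally and have bounded orbits in the fine curve graph. Theorem 1.2 shows that this cannot happen in higher genus.

**Theorem 1.4.** *If every orbit of $G\le\mathrm{Homeo}(S)$ is dense in $S$, then $G$ has unbounded orbits in $\mathcal C^\dagger(S)$.*

Section 2 introduces deviation and shows that it bounds distance in the fine curve graph. Section 3 constructs the space of fine laminations. In Section 4 we study the paths that can avoid a sequence of long arcs, and in Section 5 we use them to prove the theorems. Three elementary lemmas are proved in the appendix.

**Sources.** The chain argument is that of [Kl, Proposition 6.1], and goes back to Kobayashi ([Ko]) and Luo (see [MM]). Measuring the width of subarcs of bounded size is an idea of [BHW2], where width is taken relative to a given foliation or geodesic lamination. Bounded deviation is the direct analogue of the condition in [GM1], and we claim no novelty for its formulation. Our use of minimal sets is in the spirit of Gottschalk and Hedlund ([GH]), and the finite set of curves in Proposition 5.3 is modeled on the reduction systems of [BLM].

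## 2. Dual Trees and the Fine Curve Graph

Let $\Pi$ be the deck group of $\mathbf H^2\to S$. A *curve* is a topologically embedded circle in $S$ that is not null-homotopic, and $d^\dagger$ denotes distance in $\mathcal C^\dagger(S)$. Closed geodesics need not be simple unless we say so. Two geodesics *cross* if they meet transversely. A geodesic $\ell\subset\mathbf H^2$ *separates* two sets if they lie in opposite open half-planes. We write $N_r(X)$ for the closed $r$-neighborhood of $X$.

A lift $\tilde g$ of a homeomorphism $g$ is a quasi-isometry that normalizes $\Pi$. Its extension to the circle at infinity gives a permutation $\tilde g_*$ of the geodesics of $\mathbf H^2$. This induces a permutation $g_*$ of the closed geodesics of $S$, which preserves simplicity and crossing. For each $r$ there is an $r'$ with $\tilde g(N_r(\ell))\subset N_{r'}(\tilde g_*\ell)$ for all $\ell$.

**Width and deviation.** Let $\gamma$ be a simple closed geodesic. Its lifts are *walls*, and the closures of their complementary regions are *chambers*. Distinct walls are at least some distance $\epsilon=\epsilon(\gamma)>0$ apart. The dual tree $T_\gamma$ has a vertex for each chamber and an edge for each wall.

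Choose a positive side of $\gamma$. Let $p_\gamma:\mathbf H^2\to T_\gamma$ send a point to the chamber containing it, using the positive side for points on a wall. This map is $\Pi$-equivariant.

The *width* $w_\gamma(X)$ of a compact set $X\subset\mathbf H^2$ is the largest number of walls that separate two points of $X$. It differs from the diameter of $p_\gamma(X)$ by at most 2.

For a homeomorphism $g$, the function
$$x\longmapsto d\big(p_{g_*\gamma}(\tilde gx),\ \tilde g_*p_\gamma(x)\big)\tag{2.1}$$
is $\Pi$-invariant and bounded on compact sets, hence bounded. It does not depend on the lift. When $g_*\gamma=\gamma$, we call its maximum the *deviation* $\mathrm{dev}_\gamma(g)$. The triangle inequality gives
$$\mathrm{dev}_\gamma(gh)\le \mathrm{dev}_\gamma(g)+\mathrm{dev}_\gamma(h).\tag{2.2}$$

A group preserving the isotopy class of $\gamma$ has *bounded deviation along $\gamma$* if $\mathrm{dev}_\gamma$ is bounded on it. If $\tilde f$ commutes with $\Pi$, then $\tilde f_*$ is the identity. So for the group $\langle f\rangle$ this agrees with the definition in the introduction.

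**Deviation bounds distance.** The following proposition proves that (3) implies (1) in Theorem 1.2. Similar bounds in terms of crossing numbers appear in [BHMMW] and [DS].

**Proposition 2.1.** *If $g_*\gamma=\gamma$, then $d^\dagger(\gamma,g\gamma)\le 2\,\mathrm{dev}_\gamma(g)+5$.*

*Proof:* Choose a smooth curve $\beta$ that is transverse to $\gamma$, disjoint from $g\gamma$, and parallel and very close to $g\gamma$. The chambers visited by a lift of $\beta$ span a subtree $V$ of diameter $k\le 2\,\mathrm{dev}_\gamma(g)+2$. If $V$ is a point, then $\beta$ misses $\gamma$.

Otherwise, cut $\beta$ along $\gamma$. Consider the arcs that have both ends on the positive side of $\gamma$ and bound a disk together with a segment of $\gamma$. These disks are nested or disjoint. Pushing $\gamma$ to its positive side and across the outermost disks gives a curve $\gamma'$ that is disjoint from $\gamma$ and isotopic to it. The isotopy identifies the two dual trees.

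The new itinerary of the lift of $\beta$ is obtained from the old one by deleting each backtrack that crosses an edge positively and returns at once. Every visit to a leaf of $V$ is a backtrack. So the new subtree lies in $V$ and omits each leaf that is the positive end of its edge.

Now repeat on the negative side. The two moves together either reduce the subtree to a point or lower its diameter by at least 2. After at most $k+1$ moves we reach a curve disjoint from $\beta$. Hence $d^\dagger(\gamma,g\gamma)\le k+3$. $\Box$

## 3. The Space of Fine Laminations

Let $\mathcal K$ be the space of non-empty compact subsets of $\mathbf H^2$ with the Hausdorff metric. It is locally compact and separable, so its closed subsets form a compact metrizable space in the Chabauty topology. In this topology $L_n\to L$ means two things: each element of $L$ is a limit of elements $K_n\in L_n$, and each subsequential limit of elements $K_n\in L_n$ belongs to $L$.

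For a curve $a$, let $L(a)\subset\mathcal K$ be the closure of the set of compact subarcs of lifts of $a$. Let $\mathcal L(S)$ be the closure of the set of all $L(a)$. We call its points *fine laminations*, or simply laminations, and we write $a_n\to L$ when $L(a_n)\to L$.

Every lamination is $\Pi$-invariant. So $\mathrm{Homeo}(S)$ acts on the compact space $\mathcal L(S)$ by homeomorphisms, through any choice of lifts.

**Definition 3.1.** For $L\in\mathcal L(S)$, let $w_\gamma(L)=\sup\{w_\gamma(K):K\in L\}$. Let $\Gamma(L)$ be the set of simple closed geodesics $\gamma$ with $w_\gamma(L)<\infty$. The lamination $L$ is *filling* if $\Gamma(L)$ is empty.

We also need to measure width along sequences. A *strand* is a curve or an embedded compact arc in $S$. We write $\tilde a$ for the full preimage of a strand $a$ in $\mathbf H^2$; its components are the lifts of $a$. For a sequence of strands $\mathbf a=(a_n)$, put
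$$w_\gamma(\mathbf a)=\sup_{D}\ \limsup_{n\to\infty}\ \max\{w_\gamma(\sigma):\sigma\text{ a subarc of }\tilde a_n,\ \operatorname{diam}\sigma\le D\}.$$

**Lemma 3.2.**

1. *The set $\{L:w_\gamma(L)\le C\}$ is closed.*
2. *$\Gamma(gL)=g_*\Gamma(L)$.*
3. *If curves $a_n$ converge to $L$, then $w_\gamma(L)\le w_\gamma(\mathbf a)\le w_\gamma(L)+2$.*

*Proof:* The condition $w_\gamma(K)>C$ is open in $\mathcal K$. This gives (1) and the first inequality in (3). Part (2) holds because the function (2.1) is bounded.

For the last inequality, suppose infinitely many $\tilde a_n$ contain a subarc of diameter at most $D$ whose endpoints are separated by $M$ walls. Translate these arcs into a fixed ball. Along a subsequence the $M$ walls are the same, the endpoints converge, and the arcs converge to some $K\in L$. The limiting endpoints are separated by all of these walls except possibly the first and the last. So $w_\gamma(K)\ge M-2$. $\Box$

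## 4. Sequences of Long Arcs

A sequence of strands is *long* if the diameters of their lifts tend to infinity. A sequence of curves is always long. A *refinement* of $\mathbf a$ is a long sequence obtained by passing to a subsequence and replacing each strand by a strand contained in it. Refinement does not increase $w_\gamma$.

For a geodesic $\ell\subset\mathbf H^2$, let $s_\ell:\mathbf H^2\to\mathbf R$ be the nearest point projection to $\ell$, written in an arclength parameter.

**Definition 4.1.** Let $\eta$ be a closed geodesic with a lift $\ell$. A sequence $\mathbf a$ has a *channel of radius $r$ along $\eta$* if, for every $\lambda$ and all large $n$, there is a path in $N_r(\ell)\setminus\tilde a_n$ on which $s_\ell$ goes from $-\lambda$ to $\lambda$.

We call such a path a *$\lambda$-path*, and we always shorten it so that $|s_\ell|\le\lambda$ on it. Its diameter is then bounded independently of $n$.

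The definition does not depend on the lift or the parameter. Channels persist under refinement. Since lifts of homeomorphisms are quasi-isometries, a channel for $\mathbf a$ along $\eta$ gives a channel for $g\mathbf a$ along $g_*\eta$, in general of a different radius.

**Lemma 4.2.**

1. *Suppose $\mathbf a$ has a channel of radius $r$ along $\eta$, and fix $D$. For large $n$, no subarc of $\tilde a_n$ of diameter at most $D$ has its endpoints on opposite sides of a lift $\ell$ of $\eta$ and outside $N_r(\ell)$. In particular, if $\eta$ is simple then $w_\eta(\mathbf a)<\infty$.*
2. *Let $h\in\Pi$ be non-trivial. Suppose that for large $n$ there are path-connected sets $E_n$, all in one ball, that miss $\tilde a_n$ and satisfy $hE_n\cap E_n\neq\emptyset$. Then $\mathbf a$ has a channel along the closed geodesic covered by the axis of $h$.*

*Proof:* For (1), translate by $\Pi$ so that $\ell$ is a fixed lift and the subarc lies in a fixed ball. By Lemma 6.1 the subarc would meet every $\lambda$-path, for a suitable fixed $\lambda$. This is impossible. If $\eta$ is simple and two points are separated by $2j+1$ walls, with $j\epsilon>r$, then they lie on opposite sides of the middle wall at distance more than $r$. So $w_\eta(\mathbf a)\le 2j$.

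For (2), the set $\bigcup_j h^jE_n$ is path-connected and $h$-invariant, and it misses $\tilde a_n$. Its distance from the axis of $h$ is bounded independently of $n$. $\Box$

The first step is a partial converse to Lemma 4.2(1).

**Proposition 4.3.** *If $\mathbf a$ is long and $w_\gamma(\mathbf a)<\infty$, then some refinement of $\mathbf a$ has a channel along $\gamma$.*

*Proof:* We claim that for some $r$, along a subsequence, there are subarcs $\sigma_n\subset\tilde a_n$ with $\operatorname{diam}\sigma_n\to\infty$, each lying in the $r$-neighborhood of a single chamber.

Suppose not. Then for each $r$ there is a $D(r)$ that bounds the diameters of all such subarcs for large $n$. Put $C=w_\gamma(\mathbf a)$, and define
$$r_{C+2}=0,\qquad r_{j-1}=r_j+D(r_j)\quad(1\le j\le C+2).$$
For large $n$, take a subarc $\sigma\subset\tilde a_n$ of diameter $D(r_0)+1$. Its width is at most $C$. Fix $x\in\sigma$, and let $B_j$ be the union of the chambers within distance $j$ of $p_\gamma(x)$ in $T_\gamma$. Then $\sigma\subset B_{C+2}$.

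Assume that $\sigma\subset N_{r_j}(B_j)$ with $j\ge1$. A component of $\sigma\setminus N_{r_j}(B_{j-1})$ lies beyond a single boundary wall of $B_{j-1}$, at distance more than $r_j$ from it. So it lies within $r_j$ of the one chamber of $B_j$ beyond that wall. Its closure therefore has diameter at most $D(r_j)$. The closure also meets $N_{r_j}(B_{j-1})$, because $x\in B_0$. Hence $\sigma\subset N_{r_{j-1}}(B_{j-1})$.

By induction $\sigma\subset N_{r_0}(B_0)$, which contradicts the choice of its diameter. This proves the claim.

Next we choose a refinement $\mathbf b$ with this property: for each $D$ and large $n$, every subarc of $\tilde b_n$ of diameter at most $D$ lies within $r$ of a chamber. If the $\sigma_n$ contain subarcs of unbounded diameter that project injectively to $S$, take the $b_n$ to be their projections, along a subsequence.

Otherwise, for large $n$ the strand $a_n$ is a curve, and $\sigma_n$ wraps around it a number of times that tends to infinity. A subarc of diameter at most $D$ wraps at most $1+D/\mathrm{sys}(S)$ times, where $\mathrm{sys}(S)$ is the length of a shortest closed geodesic. For large $n$ it is therefore a translate of a subarc of $\sigma_n$, and we may take $b_n=a_n$.

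Finally, let $\ell$ be a wall. A chamber lies on one side of $\ell$, so a subarc within $r$ of a chamber cannot join the two boundary lines of $N_{r+1}(\ell)$. Lemma 6.2, with $\Sigma=N_{r+1}(\ell)$, now gives a channel for $\mathbf b$. $\Box$

**Definition 4.4.** A simple closed geodesic $\gamma$ is *principal* for a long sequence $\mathbf b$ if $\mathbf b$ has a channel along $\gamma$, and no refinement of $\mathbf b$ has a channel along a closed geodesic that crosses $\gamma$.

If $\gamma$ is principal for $\mathbf b$, then $g_*\gamma$ is principal for $g\mathbf b$. For a set $\Phi$ of closed geodesics, we write $\Phi^\perp$ for the set of simple closed geodesics that cross no member of $\Phi$.

**Proposition 4.5.** *If a long sequence has a channel, then some refinement of it has a principal geodesic.*

*Proof:* For a refinement $\mathbf b$, let $\Lambda(\mathbf b)\ne\emptyset$ be the set of closed geodesics along which $\mathbf b$ has a channel. By Lemma 6.3 we can choose $\mathbf b$ so that $\Lambda(\mathbf b)^\perp$ is minimal under inclusion. Further refinement can only enlarge $\Lambda(\mathbf b)$, so it leaves $\Lambda(\mathbf b)^\perp$ unchanged. It therefore suffices to find a geodesic in $\Lambda(\mathbf b)\cap\Lambda(\mathbf b)^\perp$.

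By Lemma 6.3 again, there is a finite non-empty $\Phi\subset\Lambda(\mathbf b)$ with $\Phi^\perp=\Lambda(\mathbf b)^\perp$. Let $r$ be a common radius for its channels, and let $X$ be a component of the union of its members. If $X$ is a simple closed geodesic, we are done. Assume it is not.

We first show that some component of $S\setminus X$ is not a disk. If all were disks, every complete geodesic in $\mathbf H^2$ would cross a lift of a geodesic in $X$. It would follow that for some $k$, any two points at distance $k$ lie on opposite sides of such a lift $\ell$ and outside $N_r(\ell)$. Indeed, otherwise we could translate a sequence of longer and longer exceptional segments so that their midpoints stay bounded. A subsequence would converge to a complete geodesic, and a lift crossing that geodesic would give a contradiction.

Since $\mathbf b$ is long, for large $n$ the set $\tilde b_n$ has a subarc of diameter at most $2k$ whose endpoints are at distance $k$. This contradicts Lemma 4.2(1).

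Hence some boundary curve of a thin regular neighborhood of $X$ is essential. Let $\gamma$ be its geodesic representative. The boundary curve misses every member of $\Phi$, so $\gamma\in\Phi^\perp$.

It remains to find a channel along $\gamma$. The boundary curve is homotopic to a closed piecewise geodesic path in $X$ that turns at each vertex it meets. Lifting this path gives lifts $\ell_0,\dots,\ell_m$ of members of $\Phi$, each crossing the next, with $\ell_m=h\ell_0$. Here $h\in\Pi$ represents $\gamma$.

The projection of $N_r(\ell_{j+1})$ to $\ell_j$ is bounded, and its two ends leave $N_r(\ell_j)$ on opposite sides. So by Lemma 6.1, for a large fixed $\lambda$, any $\lambda$-paths along $\ell_j$ and $\ell_{j+1}$ meet. For large $n$ choose $\lambda$-paths $\sigma_0,\dots,\sigma_m$ that miss $\tilde b_n$, with $\sigma_m=h\sigma_0$. Applying Lemma 4.2(2) to their union gives $\gamma\in\Lambda(\mathbf b)$. $\Box$

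The next proposition is the substitute for the fact that a minimal foliation cannot be crossed without intersection. It is essential that its bound does not involve the radius of the channel.

For a wall $\ell$ and an integer $C\ge0$, let $\Sigma_C(\ell)$ be the set of points separated from $\ell$ by at most $C$ walls. It is closed and convex, and it contains $N_\epsilon(\ell)$.

**Proposition 4.6.** *Suppose $\gamma$ is principal for $\mathbf b$ and $w_\gamma(\mathbf b)\le C$, where $C$ is an integer. Then for each $D$ and all large $n$, every path in $\mathbf H^2\setminus\tilde b_n$ of diameter at most $D$ has width at most $2C+4$.*

*Proof:* Let $r$ be the radius of a channel along $\gamma$. For a wall $\ell$, put $\Sigma(\ell)=N_{r+1}(\ell)\cap\Sigma_C(\ell)$.

We first show that for each $\lambda$ and large $n$, there is a $\lambda$-path in $\Sigma(\ell)\setminus\tilde b_n$. If there is none, Lemma 6.2 gives a subarc of $\tilde b_n$, of diameter bounded independently of $n$, whose endpoints lie on $\partial\Sigma(\ell)$ on opposite sides of $\ell$. If one endpoint lies on $\partial\Sigma_C(\ell)$, the subarc has width at least $C+1$. Otherwise both endpoints are at distance $r+1$ from $\ell$. For large $n$ the first case contradicts $w_\gamma(\mathbf b)\le C$, and the second contradicts Lemma 4.2(1).

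Now suppose the proposition fails. Pass to a subsequence, shorten the paths and translate them by $\Pi$. We obtain paths $\tau_n$ in a fixed ball that miss $\tilde b_n$, and whose endpoints are separated by the same walls $\ell_1,\dots,\ell_{2C+5}$, in this order.

Put $\ell=\ell_{C+2}$ and $\ell'=\ell_{C+4}$, and let $t$ and $t'$ generate their stabilizers in $\Pi$. The endpoints of $\tau_n$ lie outside $\Sigma(\ell)$ on opposite sides of $\ell$, and so do those of $t\tau_n$. The same holds for $\tau_n$ and $t'\tau_n$ with respect to $\ell'$.

Fix a large $\lambda$, and take $\lambda$-paths $\sigma_n\subset\Sigma(\ell)$ and $\sigma_n'\subset\Sigma(\ell')$ that miss $\tilde b_n$. By Lemma 6.1, the set
$$E_n=t\tau_n\cup\sigma_n\cup\tau_n\cup\sigma'_n\cup t'\tau_n$$
is path-connected. It lies in a fixed ball and misses $\tilde b_n$. The element $h=t\,t'^{-1}$ carries $t'\tau_n$ to $t\tau_n$, so $hE_n$ meets $E_n$.

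The stabilizers of distinct walls intersect trivially. So the fixed sets of $t$ and $t'$ in $T_\gamma$ are the closed edges $\ell$ and $\ell'$. These are disjoint, since the edge $\ell_{C+3}$ lies between them. A product of two tree isometries with disjoint non-empty fixed sets has no fixed point. Hence $h$ preserves no chamber, and its axis crosses a wall.

By Lemma 4.2(2), our subsequence has a channel along a closed geodesic that crosses $\gamma$. This contradicts the assumption that $\gamma$ is principal. $\Box$

## 5. Groups with Bounded Orbits

We begin by showing that filling laminations lie at infinite distance in the fine curve graph. This proves that (1) implies (2) in Theorem 1.2.

**Proposition 5.1.** *If a sequence of curves is bounded in $\mathcal C^\dagger(S)$ and converges to a lamination $L$, then $L$ is not filling.*

*Proof:* Let $(a_n)$ be the sequence, and fix a simple closed geodesic $\gamma_0$. After passing to a subsequence, $d^\dagger(\gamma_0,a_n)$ has a constant value $M$. Choose chains
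$$\gamma_0=a_n^0,\ a_n^1,\ \dots,\ a_n^M=a_n$$
in which consecutive curves are disjoint, and write $\mathbf a^i=(a_n^i)_n$. We show by induction on $i$, passing to subsequences as needed, that $\mathbf a^i$ has finite width along some simple closed geodesic. For $i=0$ we can use $\gamma_0$.

Assume the statement for $i$. By Propositions 4.3 and 4.5, some refinement $\mathbf b$ of $\mathbf a^i$ has a principal geodesic $\gamma$. By Lemma 4.2, $w_\gamma(\mathbf b)<\infty$. The curve $a_n^{i+1}$ misses $b_n$, so Proposition 4.6 gives $w_\gamma(\mathbf a^{i+1})<\infty$ along this subsequence.

The case $i=M$, with Lemma 3.2(3), shows that $\Gamma(L)\neq\emptyset$. $\Box$

Next we show that a lamination that is not filling controls the deviation of a homeomorphism.

**Proposition 5.2.** *Suppose $L$ is not filling. Then there are a geodesic $\gamma\in\Gamma(L)\cap\Gamma(L)^\perp$ and a constant $A$ such that every homeomorphism $g$ with $g_*\gamma=\gamma$ satisfies*
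$$\mathrm{dev}_\gamma(g)\le 2\,w_\gamma(gL)+A.$$

*Proof:* Choose curves $a_n\to L$. By Lemma 3.2 and Propositions 4.3 and 4.5, some refinement $\mathbf b$ of $\mathbf a$ has a principal geodesic $\gamma$. Let $r$ be the radius of its channel.

Push $a_n$ off itself, inside a collar, by a distance less than $1/n$. The resulting curves miss $b_n$, and every element of $L$ is a limit of subarcs of their lifts. So Lemma 4.2 and Proposition 4.6 show that $\gamma\in\Gamma(L)$.

If $\eta\in\Gamma(L)$, then $w_\eta(\mathbf b)<\infty$, so a refinement of $\mathbf b$ has a channel along $\eta$. Since $\gamma$ is principal, $\eta$ does not cross $\gamma$. Thus $\gamma\in\Gamma(L)^\perp$.

Now let $g_*\gamma=\gamma$. Put $C=w_\gamma(gL)+2$, which is finite by Lemma 3.2(2), and $C'=2C+4$. The geodesic $\gamma$ is principal for $g\mathbf b$, and $w_\gamma(g\mathbf b)\le C$ by Lemma 3.2(3). Let $j$ be the least integer with $(j-1)\epsilon>r$. We will show that $\mathrm{dev}_\gamma(g)\le j+C'+1$, which proves the proposition with $A=j+9$.

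Suppose instead that for some $x$, the path in $T_\gamma$ from $p_\gamma(x)$ to $\tilde g_*^{-1}p_\gamma(\tilde gx)$ has edges $\ell_1,\dots,\ell_M$ with $M\ge j+C'+2$. Put $\ell=\ell_j$ and $\ell'=\tilde g_*\ell$. Call the side of $\ell$ containing $x$ the *near* side, and transfer this name to $\ell'$ by $\tilde g_*$.

The point $x$ lies outside $N_r(\ell)$. The point $\tilde gx$ is separated from $\ell'$ by the walls $\tilde g_*\ell_{j+1},\dots,\tilde g_*\ell_{M-1}$, so it lies outside $\Sigma_{C'}(\ell')$ on the far side.

Choose $r'$ with $\tilde g(N_r(\ell))\subset N_{r'}(\ell')$. Consider the ray from $x$ that leads perpendicularly away from $\ell$. It misses $N_r(\ell)$, and its image under $\tilde g$ converges to a point at infinity strictly on the near side of $\ell'$. So it has an initial segment $\tau$ such that $\tilde g\tau$ ends outside $N_{r'}(\ell')$ on the near side. The endpoints of $\tilde g\tau$ thus lie on opposite sides of $\ell'$ and outside the convex set
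$$\Sigma=N_{r'}(\ell')\cap\Sigma_{C'}(\ell').$$

Every other wall is at least $\epsilon$ from $\ell'$. So there is a constant $\kappa$ such that the closed half-plane beyond any other wall projects to a set of diameter at most $\kappa$ in $\ell'$.

Take $\lambda$-paths $\sigma_n\subset N_r(\ell)\setminus\tilde b_n$. We fix $\lambda$ so large that the endpoints of $\tilde g\sigma_n$ project to $\ell'$ more than $\kappa$ apart, and on opposite sides of the projection of $\tilde g\tau$. The paths $\tilde g\sigma_n$ have bounded diameter and miss the lifts of $gb_n$. By Proposition 4.6, they have width at most $C'$ for large $n$.

It follows that $\tilde g\sigma_n\subset\Sigma$. Otherwise some point $y$ of this path is separated from $\ell'$ by $C'+1$ walls. By the choice of $\kappa$, one endpoint of the path is outside the closed half-plane beyond the first of these walls. All $C'+1$ walls then separate that endpoint from $y$, which contradicts the bound on width.

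By Lemma 6.1, $\tilde g\sigma_n$ meets $\tilde g\tau$. But $\sigma_n$ lies in $N_r(\ell)$ and $\tau$ misses $N_r(\ell)$. This is a contradiction. $\Box$

We will use a standard fact about minimal actions. Suppose $G$ acts minimally on a compact space $\Omega$, and $G_0$ is a normal subgroup of finite index. Then $\Omega$ is a finite disjoint union of $G_0$-minimal sets. Indeed, the finitely many translates of one $G_0$-minimal set are all $G_0$-minimal, and their union is closed and $G$-invariant.

The remaining implication of Theorem 1.2, from (2) to (3), is the next proposition applied to the closure of $G\cdot L(\alpha)$.

**Proposition 5.3.** *Suppose $G$ preserves a non-empty closed subset of $\mathcal L(S)$ that contains no filling lamination. Then a subgroup of finite index in $G$ has bounded deviation along some simple closed geodesic.*

*Proof:* By compactness, the closed set contains a minimal non-empty closed $G$-invariant set $\Omega$. Consider the closed sets
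$$\{L'\in\Omega:w_\eta(L')\le C\},$$
where $\eta$ is a simple closed geodesic and $C$ is an integer. There are countably many of them, and their boundaries in $\Omega$ are nowhere dense. By Baire's theorem some $L\in\Omega$ lies on none of these boundaries. Then for each $\eta\in\Gamma(L)$, the function $w_\eta$ is bounded on a neighborhood of $L$ in $\Omega$.

Let $\gamma$ and $A$ be given by Proposition 5.2 for this $L$. By Lemma 6.3, choose a finite set $\Phi\subset\Gamma(L)$ that contains $\gamma$ and satisfies $\Phi^\perp=\Gamma(L)^\perp$. There are an open neighborhood $U$ of $L$ in $\Omega$ and a constant $C$ such that $w_\eta\le C$ on $U$ for all $\eta\in\Phi$.

We claim that the orbit of $\gamma$ under $G$ is finite. Let $\Delta$ be the set of members of $\Phi^\perp$ that cross no member of $\Phi^\perp$. They are pairwise disjoint, so $\Delta$ is finite. It contains $\gamma$, because $\gamma$ lies in both $\Phi$ and $\Phi^\perp$.

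Suppose $gL\in U$. Then $\Phi\subset\Gamma(gL)=g_*\Gamma(L)$, and so
$$g_*(\Phi^\perp)=\big(g_*\Gamma(L)\big)^\perp\subset\Phi^\perp .$$
The decreasing sequence $g_*^k(\Phi^\perp)$ stabilizes by Lemma 6.3. Hence $g_*(\Phi^\perp)=\Phi^\perp$, and $g_*\Delta=\Delta$.

By minimality and compactness, finitely many translates $f_iU$, with $f_i\in G$, cover $\Omega$. For any $g\in G$ some $f_i^{-1}gL$ lies in $U$, so $g_*\gamma\in (f_i)_*\Delta$. This proves the claim.

Let $G_0$ be the kernel of the action of $G$ on the orbit of $\gamma$. It is normal and of finite index, so $L$ lies in a $G_0$-minimal set. Finitely many translates $h_iU$, with $h_i\in G_0$, cover that set. Given $g\in G_0$, choose $i$ with $h_i^{-1}gL\in U$. By (2.2) and Proposition 5.2,
$$\mathrm{dev}_\gamma(g)\le\mathrm{dev}_\gamma(h_i)+\mathrm{dev}_\gamma(h_i^{-1}g)\le\max_i\mathrm{dev}_\gamma(h_i)+2C+A .$$
This bound does not depend on $g$. $\Box$

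Theorem 1.2 is now proved. If $f$ is isotopic to the identity, then all its powers preserve every isotopy class. By (2.2), deviation is bounded on $\langle f\rangle$ as soon as it is bounded on a subgroup of finite index. This gives Theorem 1.1, and with it Theorem 1.3.

*Proof of Theorem 1.4:* Suppose $G$ acts minimally on $S$ and has bounded orbits in $\mathcal C^\dagger(S)$. By Theorem 1.2, a normal subgroup $G_0$ of finite index has bounded deviation along some $\gamma$. Since $S$ is connected, $G_0$ also acts minimally on $S$.

Let $q:\mathbf H^2\to T_\gamma$ be a continuous $\Pi$-equivariant map that sends thin collars of the walls onto the edges, and the rest of each chamber to its vertex. For $x\in\mathbf H^2$, the set
$$O(x)=\{\tilde g_*^{-1}q(\tilde gx):g\in G_0\}$$
is bounded. It satisfies $O(\tilde hx)=\tilde h_*O(x)$ for every lift $\tilde h$ of an element of $G_0$. Its diameter therefore descends to a lower semicontinuous $G_0$-invariant function on $S$. The sublevel sets are closed and invariant, so the diameter has a constant value $2\rho$.

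Let $c(x)$ be the center of $O(x)$, that is, the unique point of the tree within $\rho$ of all of $O(x)$. If two points of $O(x)$ are more than $2\rho-\delta$ apart, then $c(x)$ is within $\delta/2$ of their midpoint. Each point $\tilde g_*^{-1}q(\tilde gx)$ varies continuously with $x$, so $c$ is continuous.

The image of $c$ is connected and $\Pi$-invariant. It is therefore unbounded and contains an entire edge. So the distance from $c(x)$ to the vertex set defines a continuous non-constant $G_0$-invariant function on $S$. This contradicts minimality. $\Box$

## 6. Appendix

We collect here two facts of plane topology and a finiteness property of closed geodesics.

**Lemma 6.1.** *Let $\Sigma\subset\mathbf H^2$ be a closed convex set containing a geodesic $\ell$. Let $\tau$ be a path whose endpoints lie outside $\Sigma$ and on opposite sides of $\ell$. Let $\sigma$ be a path in $\Sigma$ whose endpoints project under $s_\ell$ to opposite sides of the interval $s_\ell(\tau)$. Then $\sigma$ meets $\tau$.*

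*Proof:* Extend $\tau$ at both ends by rays leading perpendicularly away from $\ell$. By convexity these rays miss $\Sigma$. Use $s_\ell$ and the signed distance to $\ell$ as horizontal and vertical coordinates. The extended path runs from the bottom to the top of the vertical strip over $s_\ell(\tau)$, and $\sigma$ passes from one side of this strip to the other. So $\sigma$ meets the extended path, and it can do so only on $\tau$. $\Box$

**Lemma 6.2.** *Let $\Sigma$ be closed and convex, with $N_\delta(\ell)\subset\Sigma\subset N_r(\ell)$ for some $\delta,r>0$. Let $R=\Sigma\cap\{|s_\ell|\le\lambda\}$, and let $a$ be a strand. Then either $R\setminus\tilde a$ contains a path from $s_\ell=-\lambda$ to $s_\ell=\lambda$, or $R$ contains a subarc of $\tilde a$ with endpoints on $\partial\Sigma$, on opposite sides of $\ell$.*

*Proof:* The set $R$ is compact and convex, with non-empty interior. Identify it with a square whose left and right sides are $s_\ell=\mp\lambda$. Subdivide it as a fine Hex board, and color black the closed cells that meet $\tilde a$. By the Hex theorem ([Ga]), either a chain of white cells joins left to right, or a chain of black cells joins top to bottom.

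In the first case we have the required path. If the second case occurs for arbitrarily fine boards, a Hausdorff limit of the black chains is a continuum in $\tilde a\cap R$ joining top to bottom. A continuum in $\tilde a$ is a subarc of one lift. $\Box$

**Lemma 6.3.** *Every set $\Phi$ of closed geodesics has a finite subset $\Phi_0$ with $\Phi_0^\perp=\Phi^\perp$. Consequently every decreasing sequence $\Phi_1^\perp\supset\Phi_2^\perp\supset\cdots$ stabilizes.*

*Proof:* If there is no such finite subset, we can choose $\eta_1,\eta_2,\ldots\in\Phi$ and simple closed geodesics $\gamma_1,\gamma_2,\dots$ such that $\gamma_j$ crosses $\eta_j$ but crosses no $\eta_i$ with $i<j$.

On Teichmüller space, let $m_{ij}$ be the derivative of the length of $\eta_i$ along the twist flow about $\gamma_j$. These functions are real-analytic, and $m_{ij}=0$ for $i<j$. The length of $\eta_j$ is unbounded under twisting about $\gamma_j$, so $m_{jj}$ is not identically zero.

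Hence for every $k$, the triangular matrix $(m_{ij})_{i,j\le k}$ is invertible at some point. The first $k$ twist vectors are linearly independent at that point. This is impossible when $k$ exceeds the dimension of Teichmüller space.

For the second statement, apply the first to $\bigcup_i\Phi_i$. $\Box$
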